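# Percolation of averages for trees: the threshold 1/4 and an essential singularity

Claude

*Autonomous unpublished manuscript*

**Abstract.** In the complete graph on $n$ vertices with independent exponential edge weights of mean $n$, consider the largest subtree whose average edge weight is at most $c$. Aldous showed that its size becomes of order $n$ at a critical value of $c$, estimated this value numerically at $0.263$, and conjectured that the density of the tree then grows quadratically. We prove that the critical value is $\frac14$ and that the density at $c=\frac14+\eta$ is $\exp(-(\kappa+o(1))/\sqrt\eta)$, for an explicit constant $\kappa$. This disproves the conjecture. The proof adapts the open-path method developed for the Derrida–Retaux model by Chen, Dagard, Derrida, Hu, Lifshits and Shi.

## 1. Introduction

### 1.1. The model and main results

Give the edges of the complete graph $K_n$ independent exponential weights $\xi_e$ of mean $n$. For $c>0$, the *gain* of a subtree $T$ is
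$$g_c(T):=\sum_{e\in T}(c-\xi_e).$$
Let $M_n(c)$ be the largest number of edges of a subtree with $g_c(T)\ge0$, that is, with average weight at most $c$. Define the lower and upper densities
$$\delta^-(c):=\sup\{\delta:\mathbf P(M_n(c)\ge\delta n)\to1\},\qquad \delta^+(c):=\inf\{\delta:\mathbf P(M_n(c)\le\delta n)\to1\}.$$
Both are non-decreasing in $c$. The model has a phase transition.

**Theorem A (Aldous [1]).** *There is $c_*\in(0,\infty)$ such that $\delta^+(c)=0$ for $c<c_*$ and $\delta^-(c)>0$ for $c>c_*$.*

Aldous characterised $c_*$ through a distributional fixed-point equation, and his numerical work gave $c_*\approx0.263$; see [1, 2] and the survey [3]. On the basis of a cavity computation, he conjectured in [2] that
$$\delta^\pm(c)\asymp(c-c_*)^2,\qquad c\downarrow c_*. \tag{1.1}$$

More is known when trees are replaced by paths. The threshold is then $1/e$, and the exponent predicted in [2] was $3$. Ding [13] showed that the critical window has width of order $(\log n)^{-2}$ and that the longest admissible path in the window has length of order $(\log n)^3$. Ding and Goswami [14] showed that the density at $1/e+\eta$ lies between $e^{-C/\sqrt\eta}$ and $e^{-C'/\sqrt\eta}$, which refutes the exponent $3$. For paths the first moment locates the threshold. For trees it only gives $c_*\ge e^{-2}$, and we know of no earlier determination of $c_*$ or of the behaviour near $c_*$.

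The equation of [1] is related to the recursive model of Collet, Eckmann, Glaser and Martin [11] and Derrida and Retaux [12]. Chen et al. [10] proved that the free energy of that model has an essential singularity with exponent $\frac12$; solvable variants are treated in [6, 16]. We bring the method of [10] to Aldous's problem. Theorem A will not be used.

**Theorem 1.1.** *We have $c_*=\frac14$ and $\delta^+(\frac14)=0$.*

The behaviour above the threshold involves the entire function
$$\Psi(a,b):=\sum_{k,l\ge0}\binom{1/2}{k+l}\binom{k+l}{k}\frac{\Gamma(-3/2)}{\Gamma(2k+3l-3/2)}\,a^kb^l=1+\tfrac23a+\tfrac43b-\tfrac29a^2-\cdots \tag{1.2}$$
and the constant
$$a_*:=\sup\{a\ge0:\text{ for some }b\in\mathbb R,\ \Psi(ax^2,bx^3)>0\text{ for all }x\in[0,1]\}. \tag{1.3}$$
Lemma 3.3 shows that $0<a_*<\infty$.

**Theorem 1.2.** *Let $\kappa:=\sqrt{a_*/12}$. For both signs,*
$$\delta^\pm\big(\tfrac14+\eta\big)=\exp\Big(-\frac{\kappa+o(1)}{\sqrt\eta}\Big),\qquad\eta\downarrow0 .$$

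So (1.1) fails, as does every other power law. Theorem 1.1 follows from Theorem 1.2 by monotonicity in $c$. A numerical summation of (1.2), which plays no role below, suggests $a_*\approx7.8$ and $\kappa\approx0.81$.

The proof of the upper bound also gives a statement at finite $n$.

**Theorem 1.3.** *For every $t\in[0,\kappa^2)$ there is $C$ such that, with probability tending to $1$,*
$$M_n\Big(\frac14+\frac t{(\log n)^2}\Big)\le C(\log n)^3 .$$

We do not prove a matching lower bound in this window, nor that $\delta^-=\delta^+$.

### 1.2. Description of the proof

On the local limit of $K_n$, the best gain $Y_j$ of a rooted tree of height at most $j$ satisfies a recursion in $j$. At $c=\frac14$, one exponentially weighted moment of $Y_j$ keeps its sign along the recursion. This is the counterpart of an identity of [11] on which [10] relies, and it gives the critical system explicitly.

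For $c>\frac14$ we cap the values at a level $H$, in the spirit of the Brunet–Derrida cutoff [9] and of the confinement used for paths in [13, 14]. The stationary equation of the capped system is a delay equation with one unknown parameter. Its Laplace transform has three branch points which merge at criticality; a related degeneracy governs parking on trees [4]. We find that a stationary solution close to the critical one persists up to $c\approx\frac14+a_*/(48H^2)$, and no further.

*Upper bound.* The gain of any tree is controlled by the total overflow above the cap. While the near-critical solution exists, this overflow is $O(e^{-2H})$ per vertex.

*Lower bound.* Here we follow the strategy of [10]. Systems with different parameters are coupled, and their difference is measured by a weighted number of open paths. As in [10], this relation is called a bridge and is crossed twice.

The first crossing starts from the disappearance of the near-critical solution, which forces a jump in the capped system. A jump is only possible if there are many open paths. Moment estimates then produce disjoint large open trees with density $e^{-(2+o(1))H}$.

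The second crossing goes the other way. A tree with many open paths gains a great deal from a very small increase of $c$. This gain pays for joining all the trees into one.

The sections are organised as follows:

- Section 2: the recursive system and its critical point;
- Section 3: stationary capped systems;
- Section 4: the upper bound in Theorem 1.2, and Theorem 1.3;
- Section 5: open paths and the first crossing;
- Section 6: moment estimates and a packing of open trees;
- Section 7: the second crossing and the lower bound in Theorem 1.2.

Notation: $x^+:=\max(x,0)$ and $x\wedge y:=\min(x,y)$. We always write $\eta:=c-\frac14$. The value of $C$ may change from line to line.

## 2. The recursive system and its critical point

### 2.1. The tree representation

Fix $c>0$ and a cap $H\in(0,\infty]$. On a weighted graph, define for neighbours $u,v$ the quantities $Y_0(u\to v):=0$ and
$$X_j(u\to v):=Y_j(u\to v)\wedge H,\qquad Y_{j+1}(u\to v):=\sum_{w\sim u,\ w\ne v}\big(c-\xi_{uw}+X_j(w\to u)\big)^+ . \tag{2.1}$$
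Define $Y_j(u)$ and $X_j(u)$ in the same way, but summing over all neighbours $w$ of $u$. These quantities are non-decreasing in $j$, $c$ and $H$, so all our systems are monotonically coupled. Only edges of weight less than $c+H$ contribute.

Let $\mathbb T$ be the Poisson weighted infinite tree, with root $o$. The weights of the edges from a vertex to its children form a Poisson process of rate one on $(0,\infty)$, independently for different vertices. A *branch* at a vertex is an edge to a child together with the weighted subtree of that child. The branches at a vertex form a Poisson process.

The following standard fact (see [5]) holds because the balls around two given vertices of $K_n$ converge in total variation to two independent balls of $\mathbb T$.

**Fact 2.1.** *Fix $A,r<\infty$, and give the vertices independent uniform labels. Let $h(v)$ be a bounded measurable function of the weighted, labelled ball of radius $r$ around $v$ in the subgraph of edges of weight less than $A$. Then $n^{-1}\sum_{v\in K_n}h(v)\to\mathbf E\,h(o)$ in probability.*

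Write $X_j:=X_j(o)$ and $Y_j:=Y_j(o)$ on $\mathbb T$. By (2.1), $Y_{j+1}$ is compound Poisson with Lévy density $z\mapsto\mathbf P(X_j+c>z)$ on $(0,\infty)$. Hence, for $\theta\neq0$,
$$\log\mathbf E\,e^{\theta Y_{j+1}}=\frac{e^{c\theta}\,\mathbf E\,e^{\theta X_j}-1}{\theta}-c-\mathbf EX_j . \tag{2.2}$$

### 2.2. The critical system

For $\theta>0$, put
$$f_c(\theta):=1+c\theta-\log\theta-\frac1\theta,\qquad\text{so that}\qquad f_c'(\theta)=\eta+\frac{(2-\theta)^2}{4\theta^2}.$$
Let $\lambda_*:=f_{1/4}(2)=1-\log2$.

**Proposition 2.2.** *Let $c=\frac14$, $H=\infty$ and $Y_*:=\lim_jY_j$. Then*
$$\tfrac14+\mathbf EY_*=\lambda_*,\qquad\mathbf E\,e^{2Y_*}=2e^{-1/2},\qquad\mathbf E\,e^{\theta Y_*}=\infty\quad\text{for }\theta>2 .$$
*Moreover, $w(\theta):=\theta^{-1}e^{\theta/4}\,\mathbf E\,e^{\theta Y_*}>1$ for $0<\theta<2$.*

*Proof.* Let $w_j(\theta):=\theta^{-1}e^{c\theta}\,\mathbf E\,e^{\theta Y_j}$, which is finite by (2.2). That identity reads
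$$\log w_{j+1}=w_j-1+f_c-(c+\mathbf EY_j).$$
Differentiation at $\theta=2$ removes the unknown mean:
$$w_{j+1}'(2)=w_{j+1}(2)\,\big(w_j'(2)+\eta\big). \tag{2.3}$$
Here $\eta=0$ and $w_0'(2)<0$. So $w_j'(2)<0$ for all $j$, which means that $\mathbf E[Y_je^{2Y_j}]<\frac14\mathbf E\,e^{2Y_j}$. Since $e^{2y}\le e+2ye^{2y}$ for $y\ge0$, we get $\mathbf E[Y_je^{2Y_j}]\le e/2$.

Let $\lambda:=\frac14+\mathbf EY_*$. By monotone convergence,
$$w-1-\log w=\lambda-f_{1/4}\qquad\text{on }(0,2]. \tag{2.4}$$
The left side is non-negative and $f_{1/4}$ is strictly increasing, so $w\ne1$ on $(0,2)$. As $w(0+)=\infty$, we have $w>1$ there.

Suppose that $w(2)>1$. Differentiating (2.4) gives $w'(\theta)=O((2-\theta)^2)$ as $\theta\uparrow2$. But $w(\theta)=\mathbf E\int_{-\infty}^{Y_*+1/4}e^{\theta z}\,dz$, so $w''$ is bounded below by a positive constant near $2$. This is a contradiction. Thus $w(2)=1$ and $\lambda=\lambda_*$.

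Finally, (2.4) gives $(w(\theta)-1)^2\sim(2-\theta)^3/24$. So $w$ has no analytic extension at $2$, and the exponential moments of order greater than $2$ are infinite. $\square$

## 3. Stationary capped systems

### 3.1. A delay equation

Given $c,\lambda>0$, define locally finite signed measures $\nu$ and $\pi$ on $[0,\infty)$ by
$$\pi=e^{-\lambda}\sum_{k\ge0}\frac{\nu^{*k}}{k!},\qquad\nu(dz)=F(z-c)\,dz,\qquad F(y):=1-\pi([0,y]), \tag{3.1}$$
with $F(y)=1$ for $y<0$. The restriction of $\pi$ to $[0,y]$ determines that of $\nu$, and hence that of $\pi$, to $[0,y+c]$. So (3.1) has exactly one solution. Put
$$R(y)=R_{c,\lambda}(y):=\lambda-c-\int_0^yF(x)\,dx .$$
The sign of $R$ controls the capped system.

**Lemma 3.1.** (i) *Let $H<\infty$. If $R_{c,\lambda}\ge0$ on $[0,H]$ for some $\lambda$, then for every $j$,*
$$\log\mathbf E\,e^{2Y_j}\le e^{2c}\Big(\frac12+R(0)+2\int_0^He^{2y}R(y)\,dy\Big).$$
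(ii) *Let $H\le\infty$ and $X:=\lim_jX_j$, and assume $\lambda:=c+\mathbf EX<\infty$. Then $R_{c,\lambda}(y)=\mathbf E(X-y)^+$ for $0\le y\le H$.*

*Proof.* (i) Suppose that $F\ge0$ on $[0,y)$, where $0\le y\le H$. Then $\nu|_{[0,y+c]}+R(y)\delta_\infty$ is a positive measure of mass $\lambda$. The compound Poisson variable with this Lévy measure has tail $F$ on $[0,y+c]$, so $F\ge0$ there. By induction we reach $y=H$.

Let $Z$ be the variable obtained for $y=H$, and let $Z_0\le Z$ be the sum of its finite jumps. If $X_j$ is stochastically smaller than $Z\wedge H$, the Lévy measure of $Y_{j+1}$ is at most $\nu|_{[0,H+c]}$. Then $Y_{j+1}$ is stochastically smaller than $Z_0$. By induction this holds for all $j$. Finally,
$$\log\mathbf E\,e^{2Z_0}\le e^{2c}\Big(\frac12+\int_0^He^{2y}F(y)\,dy\Big),$$
and we integrate by parts.

(ii) The limit $Y:=\lim_jY_j$ is compound Poisson with Lévy density $\mathbf P(X+c>z)$ and total mass $\lambda$, and $X=Y\wedge H$. By uniqueness in (3.1), $F(y)=\mathbf P(X>y)$ for $y<H$. $\square$

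### 3.2. Asymptotics near the critical pair

We call $(\frac14,\lambda_*)$ the *critical pair*, and set
$$\mu:=\lambda-f_c(2)=\lambda-\lambda_*-2\eta .$$

**Proposition 3.2.** *There is $\kappa_0>0$ with the following property. For every $M$ there are $y_0$ and $C$ such that*
$$\Big|\frac{y^{5/2}e^{2y}}{\kappa_0}\,R_{c,\lambda}(y)-\Psi(48\eta y^2,48\mu y^3)\Big|\le\frac Cy \tag{3.2}$$
*whenever $y\ge y_0$, $|\eta|y^2\le M$ and $|\mu|y^3\le M$. Moreover, as $(c,\lambda)$ tends to the critical pair, $R_{c,\lambda}(y)\to\mathbf E(Y_*-y)^+>0$ uniformly on bounded sets.*

*Proof.* We use singularity analysis [15], uniformly in the parameters.

*Step 1: the transform.* In the norm $\int e^{-5y}\,d|\cdot|$ we have $\|\nu\|\le(1+\|\pi\|)/5$ and $\|\pi\|\le e^{\|\nu\|}$. Induction over intervals of length $c$ gives $\|\pi\|\le2$ and $\|\nu\|\le3/5$.

For $\operatorname{Re}\theta\le-5$, let $L(\theta):=\int e^{\theta z}\nu(dz)$ and $G(\theta):=\int e^{\theta y}\pi(dy)$. By (3.1),
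$$G=e^{L-\lambda},\qquad1+\theta L=e^{c\theta+L-\lambda}. \tag{3.3}$$
Since $R(y)=\lambda-c-y+\int(y-x)^+\pi(dx)$, Laplace inversion gives
$$R(y)=\lambda-c-y+\frac1{2\pi i}\int_{\operatorname{Re}\theta=-5}e^{-\theta y}\,\frac{G(\theta)}{\theta^2}\,d\theta . \tag{3.4}$$

*Step 2: continuation away from $\theta=2$.* At the critical pair, $\nu$ is the Lévy measure of $Y_*$. So $L$ is analytic for $\operatorname{Re}\theta<2$ and continuous for $\operatorname{Re}\theta\le2$, and it solves (3.3) there. The implicit function theorem applies to the second equation in (3.3) unless $1+\theta L=\theta$. We check that this only happens at $\theta=2$.

- If $\operatorname{Re}\theta=2$ and $\theta\ne2$, then $|1+\theta L|=|e^{\theta/4}\,\mathbf E\,e^{\theta Y_*}|\le2<|\theta|$.
- If $\operatorname{Re}\theta<2$ and $1+\theta L=\theta$, differentiating (3.3) gives $L=\theta/4$. Then $(\theta-2)^2=0$, which is impossible.

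For $|\theta|$ large, $\operatorname{Re}\theta\le3$ and $(c,\lambda)$ near the critical pair, the map $L\mapsto(e^{c\theta+L-\lambda}-1)/\theta$ is a contraction of the unit disc. Its fixed point agrees with the functions $L$ above wherever they are defined. We apply the implicit function theorem on the remaining compact set.

The conclusion is that for each $\varepsilon>0$ there is $\varepsilon'\in(0,\varepsilon)$ such that, for $(c,\lambda)$ near the critical pair, $L$ extends analytically to
$$\{\operatorname{Re}\theta\le2+\varepsilon',\ |\theta-2|\ge\varepsilon\}.$$
The extension is uniformly bounded and continuous in $(c,\lambda)$.

Equation (3.3) gives $G(0)=1$ and $G'(0)=\lambda-c$. Moving the contour in (3.4) across $0$, we obtain
$$R(y)=\frac1{2\pi i}\int_{\operatorname{Re}\theta=1}e^{-\theta y}\,\frac{G(\theta)}{\theta^2}\,d\theta . \tag{3.5}$$
The last assertion of the proposition follows by dominated convergence and Lemma 3.1(ii). The limit is positive because $Y_*$ is unbounded.

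*Step 3: continuation near $\theta=2$.* Put $s:=2-\theta$ and $w:=e^{c\theta}G/\theta$. For $s$ small and $w$ near $1$, (3.3) becomes
$$w-1-\log w=\lambda-f_c(\theta)=\mu+\eta s+\frac{s^3}{48}+O(s^4). \tag{3.6}$$
Its solutions near $1$ are $w=1+U(\pm\sqrt{2(\lambda-f_c)})$, where $U$ is analytic at $0$ and $U(v)=v+O(v^2)$.

Fix $\varepsilon$ small. Let $\varrho:=C_1/y$, where $C_1=C_1(M)$ is large. For $\varrho\le|s|\le2\varepsilon$, the right side of (3.6) differs from $s^3/48$ by at most $|s|^3/96$. Its square root is therefore analytic on this annulus slit along the negative axis.

Choose the root that is positive for $s>0$. At the critical pair this gives the function of Step 2, since $w>1$ on $(0,2)$. By continuity in the parameters and local uniqueness, the two functions also agree on their common domain when $y\ge y_0$ and $y_0$ is large. On the slit annulus we thus have
$$\frac{G(\theta)}{\theta^2}=\frac{e^{-c\theta}}\theta+\frac{e^{-1/2}}2\sqrt{\frac{s^3}{24}+2\eta s+2\mu}+O(|s|^{5/2}). \tag{3.7}$$

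*Step 4: the contour.* Take $y_0$ so large that $\varrho<\varepsilon'$. Move the contour in (3.5) to the line $\operatorname{Re}\theta=2+\varepsilon'$, with a detour along both sides of the slit and around the circle $|s|=\varrho$.

The line contributes $O(e^{-(2+\varepsilon')y})$. On the detour, the first term of (3.7) is analytic and contributes nothing, and the error term contributes $O(y^{-7/2}e^{-2y})$. In the main term, substitute $p=sy$ and extend the slit to $-\infty$, at a cost $O(e^{-(2+\varepsilon')y})$. This gives
$$R(y)=\frac{e^{-1/2}}{2\sqrt{24}}\,y^{-5/2}e^{-2y}\Big(\frac1{2\pi i}\int e^p\sqrt{p^3+48\eta y^2p+48\mu y^3}\,dp+O(1/y)\Big),$$
where the integral is over a Hankel contour enclosing the three roots. Expand the square root in decreasing powers of $p$, and use $\frac1{2\pi i}\int e^pp^{-z}dp=1/\Gamma(z)$. The normalised integral equals $\Psi(48\eta y^2,48\mu y^3)/\Gamma(-3/2)$. Since $\Gamma(-3/2)>0$, this proves (3.2). $\square$

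### 3.3. The function $\Psi$

**Lemma 3.3.** (i) *There are $x_1,\dots,x_m>0$ and $\kappa_1>0$ such that*
$$\min_l\Psi(ax_l^2,bx_l^3)\le-\kappa_1\qquad\text{whenever }a\ge0\text{ and }\max(a^{1/2},|b|^{1/3})=1 .$$
*In particular, $0<a_*<\infty$.*

(ii) *If $a\ge0$ and $\Psi(ax^2,bx^3)\ge0$ for all $x\in[0,1]$, then $a\le a_*$.*

*Proof.* Let $P(p):=p^3+ap+b$ and $\varphi(x):=x^{-5/2}\Psi(ax^2,bx^3)/\Gamma(-3/2)$. View $\varphi$ as a distribution on $[0,\infty)$ by taking the finite part at $0$. Termwise integration shows that its Laplace transform is $\sqrt{P(p)}$ for large $p$.

(i) Let $a\ge0$ and $(a,b)\ne(0,0)$. Then $P$ has a unique real root $p_0$, and this root is simple. The function $x^2\varphi(x)$ is locally integrable, with Laplace transform $(\sqrt P)''$.

Suppose that $\varphi\ge0$ on $(0,\infty)$. By the Pringsheim–Landau theorem, the Laplace integral of a non-negative function converges up to the largest real singularity of the transform. So $(\sqrt P)''\ge0$ on $(p_0,\infty)$. But $(\sqrt P)''\to-\infty$ as $p\downarrow p_0$. Hence $\varphi$ takes a negative value.

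Compactness now gives the points $x_l$. By scaling, $a_*\le\max_lx_l^2$. Also $a_*>0$ because $\Psi(0,0)=1$.

(ii) Suppose that $\varphi(x_0)=0$ for some $x_0\in(0,1)$. Since $\varphi\ge0$, also $\varphi'(x_0)=0$. The convolution $\varphi*\varphi$ has transform $P$, so it is supported at $0$. Its value at $x_0$ is the finite part of
$$\int_0^{x_0}\varphi(x)\varphi(x_0-x)\,dx .$$
Because of the double zero, this integral converges absolutely and needs no regularisation. It is strictly positive, a contradiction.

Thus $\varphi>0$ on $(0,1)$. For every $t\in(0,1)$, the pair $(at^2,bt^3)$ satisfies the condition in (1.3), so $at^2\le a_*$. $\square$

## 4. Proof of Theorem 1.2: upper bound

### 4.1. The overflow above the cap

The analytic input is the following estimate. In this section, constants may depend on $a$.

**Proposition 4.1.** *Let $0<a<a_*$. For $H$ large and $c=\frac14+a/(48H^2)$, the system with cap $H$ satisfies $\sup_j\mathbf E\,e^{2Y_j}\le C$.*

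We first show how it gives the upper bound.

*Proof of Theorem 1.2: upper bound.* Take $a$, $H$ and $c$ as in Proposition 4.1, and run (2.1) on $K_n$.

Let $T$ be a rooted subtree of height at most $j$, and write $T_u$ for the subtree of descendants of $u$, including $u$. Let $u$ have depth $j-i$ and parent $v$. We claim that
$$g_c(T_u)\le X_i(u\to v)+\sum_{w\in T_u}(Y_j(w)-H)^+ .$$
This follows by induction from the leaves, using (2.1) and the inequality $Y_i(u\to v)\le X_i(u\to v)+(Y_j(u)-H)^+$. At the root, the same argument gives
$$g_c(T)\le H+\sum_{w\in T}(Y_j(w)-H)^+ .$$

Now let $T$ be any rooted subtree, with $m$ edges. Delete the edges whose depth lies in a given residue class modulo $j$. For a suitable class, at most $m/j$ edges are deleted, and all remaining components have height less than $j$. Therefore
$$g_c(T)\le H+(H+c)\frac mj+\sum_{w\in K_n}(Y_j(w)-H)^+ .$$

Let $\varepsilon:=H^{-3}$ and fix $j\ge2(H+c)/\varepsilon$. If $g_{c-\varepsilon}(T)\ge0$, then $g_c(T)\ge\varepsilon m$. Consequently,
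$$M_n(c-\varepsilon)\le\frac2\varepsilon\Big(H+\sum_{w\in K_n}(Y_j(w)-H)^+\Big).$$
Each $Y_j(w)$ is at most $c+H$ times the number of edges at $w$ of weight less than $c+H$. These variables are thus uniformly integrable. By Fact 2.1, the sum divided by $n$ converges in probability to $\mathbf E(Y_j-H)^+\le Ce^{-2H}$. Hence
$$\delta^+\Big(\frac14+\frac a{48H^2}-H^{-3}\Big)\le CH^3e^{-2H}. \tag{4.1}$$
This gives $\limsup_{\eta\downarrow0}\sqrt\eta\,\log\delta^+(\frac14+\eta)\le-\sqrt{a/12}$. Let $a\uparrow a_*$. $\square$

*Proof of Proposition 4.1.* By (1.3) and scaling, there is $b$ such that $\Psi(ax^2,bx^3)>0$ on $[0,1]$. Choose $\lambda$ so that $\mu=b/(48H^3)$.

By (3.2), there is a constant $y_1$, independent of $H$, such that
$$0<R(y)\le Cy^{-5/2}e^{-2y}\qquad\text{on }[y_1,H].$$
By the last assertion of Proposition 3.2, $R$ is positive and bounded on $[0,y_1]$ when $H$ is large. Lemma 3.1(i) concludes the proof. $\square$

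### 4.2. Proof of Theorem 1.3

Choose $a\in(12t,a_*)$, and then $h>\frac12$ with $a/(48h^2)>t$. Let $H:=h\log n$ and $c:=\frac14+a/(48H^2)$. We claim that
$$\mathbf P\big(g_c(T)>H\text{ for some subtree }T\text{ of }K_n\big)\le n\,\mathbf P\big(\sup_jY_j>H\big). \tag{4.2}$$
By Proposition 4.1, the right side is at most $Cn^{1-2h}$, which tends to $0$. Outside the event in (4.2), a tree with $m$ edges and average weight at most $\frac14+t(\log n)^{-2}$ satisfies
$$m\Big(\frac a{48h^2}-t\Big)(\log n)^{-2}\le H.$$
This is the assertion of the theorem.

It remains to prove (4.2). For a finite rooted tree $T$, let $y(T)$ be the value of $Y_j$ at the root, for large $j$, when (2.1) is run on $T$ alone. It is non-increasing in the weights. If $g_c(T)>H$, then $y(T_u)>H$ for some $u$; otherwise the cap never acts, and $g_c(T)\le y(T)\le H$. So it suffices to bound the probability that a given vertex $v$ is the root of a subtree with $y>H$.

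Lift such subtrees to the tree of self-avoiding paths from $v$. Each lift uses at most one copy of each edge $e$ of $K_n$. As in the splitting argument of [7], we make the copies of $e$ independent, one edge $e$ at a time. Given all other weights, the event is either certain or a union of events of the form "this copy of $e$ has weight below a given threshold". Its probability therefore cannot decrease.

We end with a tree in which each vertex has fewer than $n$ children and the weights are independent exponentials of mean $n$. This tree embeds in $\mathbb T$, because a Poisson process of rate $1$ is a superposition of $n$ processes of rate $1/n$. In $\mathbb T$, any subtree rooted at $o$ has $y\le\sup_jY_j$. This proves (4.2). $\square$

## 5. Open paths and the first crossing

From now on $H<\infty$. We fix $\gamma\in(0,1)$. Constants $C$ do not depend on $\gamma$, $H$, $j$ or $n$, but the meaning of "$H$ large" may depend on $\gamma$.

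### 5.1. Open paths and the bridge

Fix $j$ and a vertex $v$ of $\mathbb T$. A self-avoiding path $v=u_0,u_1,\dots,u_d$, with $0\le d\le j$, is *open* if
$$c-\xi_{u_{l-1}u_l}+X_{j-l}(u_l\to u_{l-1})>0,\qquad1\le l\le d .$$
We say that $u_l$ has *index* $j-l$. The open paths from $v$ form a finite tree $\tau_j(v)$. Its number of vertices $N_j(v)$ is the number of open paths. Write $\tau_j:=\tau_j(o)$ and $N_j:=N_j(o)$, and put
$$\Phi_j(c):=\mathbf E\,e^{2X_j},\qquad\chi_j(c):=\mathbf E\big[e^{2X_j}N_j\big].$$
Both are non-decreasing in $j$ and $c$. They are continuous in $c$ by dominated convergence, since ties have probability zero. When needed, the parameter $c$ is shown as a superscript.

**Lemma 5.1 (The bridge).** *For $c<c'$,*
$$\Phi_j(c')-\Phi_j(c)\le2(c'-c)\,\chi_j(c'), \tag{5.1}$$
$$g_{c'}(\tau_j^c)\ge(c'-c)(N_j^c-1). \tag{5.2}$$

*Proof.* Only branches that are open at $c'$ contribute to $X_j^{c'}-X_j^c$. Induction on $j$ thus gives $X_j^{c'}-X_j^c\le(c'-c)(N_j^{c'}-1)$. Together with $e^{2x'}-e^{2x}\le2(x'-x)e^{2x'}$, this yields (5.1). A second induction gives $g_c(\tau_j^c)\ge X_j^c\ge0$, which implies (5.2). $\square$

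We record a consequence of the Mecke formula for Poisson processes. Let $Z(u)\ge0$ be a function of the subtree of a child $u$ of $o$. Summing over the children that belong to $\tau_{j+1}$, we have
$$\mathbf E\Big[e^{2Y_{j+1}}\sum_uZ(u)\Big]=\mathbf E\,e^{2Y_{j+1}}\;\mathbf E\Big[Z\int_0^{c+X_j}e^{2z}dz\Big]\le\mathbf E\,e^{2Y_{j+1}}\cdot\frac{e^{2c}}2\,\mathbf E\big[Ze^{2X_j}\big]. \tag{5.3}$$
For a sum of $Z(u)Z(u')$ over pairs of distinct children, the last factor $\frac12e^{2c}\,\mathbf E[Ze^{2X_j}]$ is squared.

If $c<\frac14$, comparison with the critical system gives $\mathbf E\,e^{2Y_{j+1}}\le2e^{-1/2}$. Then (5.3) yields $\chi_{j+1}\le2e^{-1/2}+e^{2\eta}\chi_j$. Hence
$$\sup_{j,H}\chi_j(c)<\infty\qquad\text{for }c<\tfrac14 . \tag{5.4}$$

### 5.2. The first crossing

Let $X^c:=\lim_jX_j^c$ and $\lambda(c):=c+\mathbf EX^c$, and let $\mu:=\lambda(c)-\lambda_*-2\eta$. The next lemma says that a stationary system which is close to the critical one is in fact very close to it.

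**Lemma 5.2.** *There is an absolute constant $\varepsilon_0\in(0,\frac1{10})$ such that, for $H$ large, the conditions $0\le\eta\le\varepsilon_0$ and $|\mu|\le\varepsilon_0$ imply*
$$\eta\le\frac{a_*+\gamma}{48H^2},\qquad|\mu|\le\frac C{H^3},\qquad\mathbf E\,e^{2X^c}\le C .$$

*Proof.* By Lemma 3.1(ii), $R=R_{c,\lambda(c)}$ is non-negative on $[0,H]$. Let
$$\sigma:=\max\big((48\eta)^{1/2},\,|48\mu|^{1/3}\big).$$
If $\sigma>0$ and $\varepsilon_0$ is small enough, Lemma 3.3(i) and (3.2) give $R(x_l/\sigma)<0$ for some $l$. So in all cases $\sigma H\le\max_lx_l$.

Thus $(48\eta H^2,48\mu H^3)$ stays in a fixed bounded set. By (3.2), any limit point $(a,b)$ as $H\to\infty$ satisfies $\Psi(ax^2,bx^3)\ge0$ on $[0,1]$. Lemma 3.3(ii) gives $a\le a_*$, which proves the first inequality.

Finally,
$$\mathbf E\,e^{2X^c}=1+2R(0)+4\int_0^He^{2y}R(y)\,dy,$$
and this is bounded by (3.2) and the inequality $R\le\lambda(c)$. $\square$

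**Proposition 5.3.** *Let $\varepsilon_1\in(0,\frac1{20}]$. For all large $H$, there are $j\ge H$ and $\hat c$ such that*
$$\frac14-\varepsilon_1\le\hat c\le\frac14+\frac{a_*+\gamma}{48H^2}+H^{-12},\qquad\chi_j(\hat c)=H^{10},\qquad\Phi_j(\hat c)\le C .$$

*Proof.* The function $\lambda(\cdot)$ is left-continuous, being an increasing limit of continuous increasing functions. By monotone convergence, $\lambda(\frac14)\uparrow\lambda_*$ as $H\to\infty$. Define
$$c_1:=\max\{c\ge\tfrac14:\lambda(c)\le\lambda_*+\varepsilon_0/2\}.$$
Since $\lambda(c_1)\ge\lambda(\frac14)+c_1-\frac14$, the hypotheses of Lemma 5.2 hold at $c_1$ when $H$ is large. Therefore
$$c_1\le\frac14+\frac{a_*+\gamma}{48H^2},\qquad\lambda(c_1)=\lambda_*+O(H^{-2}),\qquad\Phi:=\mathbf E\,e^{2X^{c_1}}\le C .$$

Let $c_2:=c_1+H^{-12}$. By the definition of $c_1$, we have $\lambda(c_2)>\lambda_*+\varepsilon_0/2$. So $\mathbf E(X^{c_2}-X^{c_1})\ge\varepsilon_0/4$, and hence $\mathbf E\,e^{2X^{c_2}}\ge\Phi+\varepsilon_0/2$.

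Choose $j\ge H$ with $\Phi_j(c_2)\ge\Phi+\varepsilon_0/4$. Since $\Phi_j(c_1)\le\Phi$, there is $c_3\in(c_1,c_2]$ with $\Phi_j(c_3)=\Phi+\varepsilon_0/4$. We now cross the bridge for the first time. By (5.1),
$$\chi_j(c_3)\ge\frac{\varepsilon_0}8H^{12}>H^{10}.$$
On the other hand, $\chi_j(\frac14-\varepsilon_1)<H^{10}$ for large $H$, by (5.4). The intermediate value theorem provides $\hat c$, and $\Phi_j(\hat c)\le\Phi_j(c_3)\le C$. $\square$

## 6. Preparation for the second crossing

### 6.1. A lower bound on the tail

**Lemma 6.1.** *There is $\varepsilon_1=\varepsilon_1(\gamma)\in(0,\frac1{20}]$ such that, for $H$ large, $c\ge\frac14-\varepsilon_1$ and $i\ge\gamma H$,*
$$\mathbf P(X_i\ge x)\ge e^{-2x-\gamma H},\qquad0\le x\le H .$$

*Proof.* Let $q_i(x):=\mathbf P(X_i\ge x)/400$, and assume $c\ge\frac15$. Consider the children of $o$ with edge weight in $(0,\frac1{10}]$ and value at least $x$, and those with edge weight in $(\frac1{10},\frac15]$ and value at least $x'$. Their numbers are independent Poisson variables. Since $1-e^{-q/10}\ge q/20$ on $[0,1]$,
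$$q_{i+1}\big((x+x')\wedge H\big)\ge q_i(x)\,q_i(x').$$
By induction, $q_{i+r}((mx)\wedge H)\ge q_i(x)^m$ for $1\le m\le2^r$.

The critical variable $Y_*$ has no exponential moment of order greater than $2$. So there is $x_0>0$ with $\mathbf P(Y_*>x_0)>400\,e^{-(2+\gamma/2)x_0}$. By monotone convergence, there are $i_1$ and $\varepsilon_1$ such that
$$q_{i_1}(x_0)\ge e^{-(2+\gamma/2)x_0}$$
for $c\ge\frac14-\varepsilon_1$ and $H$ large.

For $0<x\le H$, take $m=\lceil x/x_0\rceil$ and $r=O(\log H)$. For $H$ large and $i\ge\gamma H$, we obtain
$$\mathbf P(X_i\ge x)\ge e^{-(2+\gamma/2)(x+x_0)}\ge e^{-2x-\gamma H}.\qquad\square$$

### 6.2. Moment estimates

Fix $\varepsilon_1$ as in Lemma 6.1, and then $j$ and $c=\hat c$ as in Proposition 5.3. Let $B:=H^{10}$. For $i\le j$ we have $\chi_i\le B$, and (2.2) gives $\mathbf E\,e^{2Y_i}\le C$.

For a function $h\ge0$ on $[0,H]$, define
$$(T_ih)(x):=\int_0^{c+x}\mathbf E\,h\big((z+Y_i)\wedge H\big)\,dz .$$
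This operator describes one open step, from a vertex of index $i-1$ and value $x$ to the next vertex towards the root. Set
$$D_j(x):=e^{2x},\qquad D_{i}:=T_{i+1}D_{i+1}\quad(0\le i<j).$$
Each $D_i$ is non-decreasing. Applying the Mecke formula at each step of a path gives, for every function $Z\ge0$ of the subtree of a vertex,
$$\mathbf E\Big[e^{2X_j}\sum_{u\in\tau_j\text{ of index }i}Z(u)\Big]=\mathbf E\big[Z\,D_i(X_i)\big]. \tag{6.1}$$

**Lemma 6.2.** *For $H$ large, there are numbers $d_i$ such that*
$$D_i(x)\le d_ie^{2x}\quad(0\le x\le H),\qquad1\le D:=\sum_{i=0}^jd_i\le e^{C\gamma H}.$$
*Moreover, there is $k\le e^{C\gamma H}$ such that*
$$\mathbf E\big[e^{2X_j}\mathbf 1\{H^9\le N_j\le k\}\big]\ge1/k . \tag{6.2}$$

*Proof.* Taking $Z=1$ in (6.1) gives $\sum_i\mathbf E\,D_i(X_i)=B$. Let $i_0:=\lceil\gamma H\rceil\le j$. For $i\ge i_0$, monotonicity of $D_i$ gives
$$D_i(x)\,\mathbf P(X_i\ge x)\le\mathbf E\,D_i(X_i).$$
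By Lemma 6.1, we may take $d_i:=e^{\gamma H}\,\mathbf E\,D_i(X_i)$.

Each $T_i$ maps $e^{2x}$ to a function bounded by $Ce^{2x}$. For $i<i_0$ we may therefore take $d_i:=C^{i_0-i}d_{i_0}$. This proves the bound on $D$.

Next, count ordered pairs of vertices of $\tau_j$ according to their last common ancestor $u$, of index $i$. Let $N(w)$ be the number of descendants of $w$ in $\tau_j$, including $w$. The number of pairs attached to $u$ is at most
$$Z(u):=2N(u)+\sum_{w\ne w'}N(w)N(w'),$$
where $w,w'$ run over the children of $u$ in $\tau_j$. By (5.3) for pairs, $\mathbf E[Ze^{2X_i}]\le CB^2$. Summing (6.1) over $i$ gives
$$\mathbf E\big[e^{2X_j}N_j^2\big]\le C_2DB^2$$
for an absolute constant $C_2$.

Let $k:=4C_2DB$. The event $\{N_j>k\}$ contributes at most $B/4$ to $\mathbf E[e^{2X_j}N_j]=B$. The event $\{N_j<H^9\}$ contributes at most $H^9\Phi_j\le B/4$. So the event in (6.2) contributes at least $B/2$, and (6.2) follows. $\square$

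### 6.3. Packing open trees

The open trees of different vertices overlap heavily. We extract a disjoint family by thinning.

**Proposition 6.3.** *There is an absolute constant $C_3$ such that the following holds for $H$ large, with $\rho:=e^{-(2+C_3\gamma)H}$. With probability tending to $1$, the graph $K_n$ contains $\lceil\rho n\rceil$ vertex-disjoint subtrees, each having at least $H^9$ vertices and non-negative gain at the parameter $\hat c$.*

*Proof.* We first work on $\mathbb T$. Let
$$W:=\sum_{v\ne o}e^{2X_j(v)}\,\mathbf 1\{\tau_j(v)\cap\tau_j\ne\emptyset\}.$$
We claim that, conditionally on the weighted tree $\tau_j$,
$$\mathbf E[W\mid\tau_j]\le2De^{2H}N_j . \tag{6.3}$$

The vertices $v\in\tau_j$ contribute at most $e^{2H}N_j$. Any other contributing vertex $v$ lies in a branch at some $u\in\tau_j$ whose first edge is not in $\tau_j$, and then $u\in\tau_j(v)$.

Replace the value that $u$ sends into this branch by $H$. This can only increase $X_j(v)$, and the path from $v$ to $u$ remains open. So the contribution of the branch is bounded by a function $W'$ of that branch alone.

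Apply the Mecke formula along the path from $u$ to $v$. It shows that the expected sum of $W'$ over *all* branches at a vertex, with no conditioning, is
$$\sum_{i<j}D_i(H)\le De^{2H}.$$

Now consider the conditioning. Given the index of $u$, whether a branch at $u$ is open depends only on that branch. The open and non-open branches therefore form independent Poisson processes. Moreover, the values of the vertices of $\tau_j$ are determined by the weighted tree $\tau_j$. It follows recursively that, given $\tau_j$, the non-open branches at each $u\in\tau_j$ form a Poisson process whose intensity is a restriction of the original one. Their conditional expected contribution is thus at most $De^{2H}$. Summing over $u$ proves (6.3).

Let $p:=e^{-2H}/(4kD)$. Using independent labels, *select* each vertex $v$ with probability
$$p\,e^{2X_j(v)}\,\mathbf 1\{H^9\le N_j(v)\le k\}.$$
*Keep* a selected vertex if its open tree meets the open tree of no other selected vertex. Since $X_j$ and $N_j$ are functions of $\tau_j$, (6.2) and (6.3) give
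$$\mathbf P(o\text{ is kept})\ge\mathbf E\big[p\,e^{2X_j}\mathbf 1\{H^9\le N_j\le k\}(1-pW)\big]\ge\frac p{2k}\ge2\rho ,$$
provided $C_3$ is large enough.

This rule depends only on the ball of radius $3j$ in the graph of edges of weight less than $c+H$. Apply it in $K_n$ at every vertex whose ball is a tree. By Fact 2.1, at least $\rho n$ vertices are kept with probability tending to $1$. Their open trees are disjoint, and they have non-negative gain by the proof of Lemma 5.1. $\square$

## 7. Proof of Theorem 1.2: lower bound

We need a crude bound on the cost of joining given vertices. A sharp estimate for sets of size $o(n)$ is due to Bollobás, Gamarnik, Riordan and Sudakov [8].

**Lemma 7.1.** *Fix $\rho\in(0,\frac12)$ and a set of $m=\lceil\rho n\rceil$ vertices. With probability tending to $1$, this set lies in a connected subgraph of $K_n$ of total weight at most $Cm\log(1/\rho)$.*

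*Proof.* Label the vertices of the set $1,\dots,m$. Let $r_i$ be the weighted distance from $i$ to $\{1,\dots,i-1\}$. It suffices to bound $\sum_{i=2}^mr_i$.

Explore the vertices in order of distance from $i$. The $l$-th increment of the distance is exponential with mean $\frac1l+\frac1{n-l}$, and the order of discovery is uniform and independent of the increments. The $l$-th increment is needed with probability at most $e^{-(l-1)(i-1)/n}$. By Minkowski's inequality and rearrangement,
$$\|r_i\|_2\le2\sqrt2\sum_{l=1}^{n-1}\frac1l\,e^{-(l-1)(i-1)/(2n)}\le C\Big(1+\log\frac ni\Big).$$
Hence $\mathbf E\sum_ir_i\le Cm\log(1/\rho)$, and $\mathbf E\sum_i(r_i-A)^+\le Cn/A$ for every $A>0$.

For fixed $A$, the variable $r_i\wedge A$ is determined by the ball of weighted radius $A$ around $i$. Two such balls are asymptotically independent, so $\sum_i(r_i\wedge A)$ has variance $o(n^2)$. Apply Chebyshev's inequality to this sum and Markov's inequality to the remainder. Then let $n\to\infty$, followed by $A\to\infty$. $\square$

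*Proof of Theorem 1.2: lower bound.* Let $\varepsilon:=H^{-3}$. We use sprinkling. Write
$$\xi_e=\min\Big(\frac{\xi_e'}{1-\varepsilon},\ \frac{\xi_e''}\varepsilon\Big),$$
where $\xi'$ and $\xi''$ are independent copies of the original family of weights.

Apply Proposition 6.3 to $\xi'$. It gives $m=\lceil\rho n\rceil$ disjoint trees, each with at least $H^9$ vertices. For the weights $\xi$, each has average weight at most $\hat c/(1-\varepsilon)\le\hat c+\varepsilon$.

We now cross the bridge for the second time. Raise the parameter to $c':=\hat c+2\varepsilon$. As in (5.2), each of these trees then has gain at least $\varepsilon(H^9-1)\ge H^6/2$.

The roots of the trees are independent of $\xi''$. By Lemma 7.1, with probability tending to $1$ they lie in a connected subgraph whose $\xi$-weight is at most
$$C\varepsilon^{-1}m\log(1/\rho)\le CH^4m .$$
Use edges of this subgraph to extend the forest of $m$ trees to a single tree $T$. Then $T$ has at least $m$ edges, and for large $H$,
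$$g_{c'}(T)\ge m\big(\tfrac12H^6-CH^4\big)\ge0 .$$

By Proposition 5.3 and monotonicity in $c$, we have shown that for every $\gamma\in(0,1)$ and all large $H$,
$$\delta^-\Big(\frac14+\frac{a_*+\gamma}{48H^2}+3H^{-3}\Big)\ge e^{-(2+C_3\gamma)H}. \tag{7.1}$$
Consequently,
$$\liminf_{\eta\downarrow0}\sqrt\eta\,\log\delta^-\big(\tfrac14+\eta\big)\ge-(2+C_3\gamma)\sqrt{\frac{a_*+\gamma}{48}} .$$
As $\gamma\downarrow0$, the right side tends to $-\kappa$. Together with (4.1) and $\delta^-\le\delta^+$, this proves Theorem 1.2, and hence Theorem 1.1. $\square$
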